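\documentclass[11pt, oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\HH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\PDO}{$\Psi$DO}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\Lip}{\mathrm{Lip}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Stability of the marked length spectrum]{Sharp stability estimates for the marked length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a relative error $\eps$ in the marked length spectrum causes an error $O(\eps\sqrt{\log(1/\eps)})$ in the metric, measured in $H^{-1/2}$, near any Anosov metric with an s-injective ray transform. The previously known bound was $O(\eps^{1/2})$. On every Anosov surface the new rate is optimal, even in weaker Sobolev norms, so Lipschitz stability fails. Near hyperbolic metrics in dimensions $n\ge3$, in contrast, we prove Lipschitz stability. The difference comes from the microlocal structure of the range of the ray transform.
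\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$. Suppose that it is \emph{Anosov}, i.e., that its geodesic flow is Anosov, as happens in negative curvature. Each nontrivial free homotopy class $c$ then contains exactly one closed geodesic, of length $L_g(c)$, and $L_g$ is called the \emph{marked length spectrum}. For a metric $\tilde g$ near $g$, set
\[
\mathcal L(\tilde g)=\sup_c\left|L_{\tilde g}(c)/L_g(c)-1\right|.
\]
The linearization of $L_{\tilde g}/L_g$ at $g$ is $\frac12I_2$, where
\[
I_mf(\gamma)=\frac1{\ell(\gamma)}\int_0^{\ell(\gamma)}f_{\gamma(t)}(\dot\gamma(t),\dots,\dot\gamma(t))\,\d t
\]
is the \emph{ray transform} of a symmetric $m$-tensor field $f$. Here $\gamma$ is a closed geodesic and $\ell(\gamma)$ is its length.

The transform sees only the solenoidal part $f^\sol$ of $f$, which is its orthogonal projection onto the divergence free fields ($f^\sol=f$ if $m=0$). One calls $I_m$ \emph{s-injective} if it is injective on smooth solenoidal fields. This holds for $m=0,1$ \cite{DS}, on surfaces \cite{PSU,G}, and in non-positive curvature \cite{CS}.

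Burns and Katok \cite{BK} asked whether $L_g$ determines $g$ up to isometry. The answer is yes on surfaces \cite{Otal,Croke,GLP}, and locally in any dimension when $I_2$ is s-injective \cite{GL}. Our aim is to find the modulus of continuity of that local recovery, and in particular to decide whether it is Lipschitz. We begin with the estimates available so far.

Guillarmou and Lefeuvre \cite[Theorem~3]{GL} proved that for $\tilde g$ close to $g$ in $C^N$, $N\gg1$, there is a diffeomorphism $\Phi$ with
\begin{equation}\label{GL}
\|\Phi^*\tilde g-g\|_{H^{-1-s}}\le C\mathcal L(\tilde g)^{(1-\nu)/2},\qquad 0<s\ll1,\quad \nu=O(s).
\end{equation}
Guillarmou, Knieper and Lefeuvre \cite[Theorem~1.1]{GKL} improved this to
\begin{equation}\label{GKL}
\|\Phi^*\tilde g-g\|_{H^{-1/2}}\le C\mathcal L(\tilde g)^{1/2},
\end{equation}
which is the best rate known to us. Butt \cite{Butt} obtained H\"older estimates of a global nature when $g$ is locally symmetric. Even for the linear problem, the known estimates \cite{GL,GoL} are conditional and of H\"older type:
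\begin{equation}\label{GoL}
\|f^\sol\|_{C^\beta}\le C\|I_mf\|_{\ell^\infty}^\theta\quad\text{if }\|f\|_{C^\alpha}\le1,\qquad 0<\beta<\alpha<1,
\end{equation}
with some $\theta>0$. Stability estimates for $I_m$ also enter the recent work \cite{DDMO} on the unmarked length spectrum.

On simple manifolds with boundary, on the other hand, Assylbekov and Stefanov \cite{AS} proved a sharp Lipschitz $L^2\to H^{1/2}$ estimate for the ray transform. They pointed out that the range of the transform is confined to a cone in phase space, so that an operator which is not elliptic, or is not even a \PDO, can act on that range as an elliptic \PDO. We carry this idea over to closed manifolds, where the shape of that cone turns out to govern the modulus of continuity. Set
\[
\omega(\eps)=\eps\sqrt{\log(e+1/\eps)},\qquad\omega(0)=0 .
\]

\begin{Theorem}\label{thm1}
Let $(M,g)$ be an Anosov manifold with $I_2$ s-injective, and let $N\ge4n+15$ be an integer.

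(a) For every $\tilde g$ close enough to $g$ in $C^{N+1}$, there is a diffeomorphism $\Phi$ with $\|\Phi^*\tilde g-g\|_{C^N}\le1$ and
\[
\|\Phi^*\tilde g-g\|_{H^{-1/2}}\le C\omega(\mathcal L(\tilde g)).
\]

(b) Let $n=2$. Then there are $c>0$ and smooth metrics $g_\eps$, $0<\eps\ll1$, conformal to $g$ and tending to $g$ in $C^{N+1}$ as $\eps\to0$, such that $\mathcal L(g_\eps)\le\eps$ and
\[
\|\Phi^*g_\eps-g\|_{H^{-N}}\ge c\,\omega(\eps)
\]
for every diffeomorphism $\Phi$ with $\|\Phi^*g_\eps-g\|_{C^N}\le1$.

(c) Let $n\ge3$, let $g$ have constant curvature $-1$, and let $s>1/2$. Then (a) holds with the estimate
\[
\|\Phi^*\tilde g-g\|_{H^{-s}}\le C\mathcal L(\tilde g).
\]
\end{Theorem}

We derive Theorem~\ref{thm1} from its linear version.

\begin{Theorem}\label{thm2}
Let $(M,g)$ be an Anosov manifold.

(a) If $I_m$ is s-injective and $0<\alpha<1$, then for all $f$ with $\|f\|_{C^\alpha}\le1$,
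\[
\|f^\sol\|_{H^{-1/2}}\le C\omega(\|I_mf\|_{\ell^\infty}).
\]

(b) Let $n=2$, $m\in\{0,2\}$ and $N\ge0$. There is $c>0$ such that for every small $\eps>0$ some smooth $f$ satisfies
\[
\|f\|_{C^N}\le1,\qquad\|I_mf\|_{\ell^\infty}\le\eps,\qquad\|f^\sol\|_{H^{-N}}\ge c\,\omega(\eps).
\]

(c) Let $n\ge3$ and let $g$ have constant curvature $-1$. Then for all $m\ge0$, $s>1/2$ and all continuous $f$,
\[
\|f^\sol\|_{H^{-s}}\le C\|I_mf\|_{\ell^\infty}.
\]
\end{Theorem}

Parts (a) and (b) give the exact modulus of continuity on every Anosov surface. By interpolation, Theorem~\ref{thm1}(a) also gives every H\"older exponent less than $1$ in any fixed $C^k$ norm, if $N$ is large enough. Note that Theorem~\ref{thm2}(c) needs no a priori bound. We do not know whether the logarithm can be removed in variable curvature when $n\ge3$, see Example~\ref{ex}, or whether (c) holds with $s=1/2$.

Part (a) uses the tools of \cite{GL,GKL}, and the new step is a short positivity argument. Most of the work goes into (b) and (c). By duality, a Lipschitz estimate for $I_0$ requires flow invariant signed measures with prescribed smooth projections to $M$. Projections of invariant measures have been studied for other purposes by Ledrappier and Lindenstrauss \cite{LL}, and recently by Han \cite{Han}, who considers measures with uniform projection. On surfaces, we show that the fiberwise Hilbert transform acts on even invariant measures as a \PDO, up to a term determined by the projection. Together with the commutator formula of Pestov and Uhlmann \cite{PU}, this gives a quantitative obstruction. When $n\ge3$, the microlocal range has positive codimension. In constant curvature it is nearly orthogonal to products of a function of the past and a function of the future of a geodesic, and this lets us use Riesz products as test measures.

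\section{Preliminaries}

\subsection{Sobolev spaces}
Tensor fields are real valued. We normalize the volume of $M$ and the Liouville measure on the unit sphere bundle $SM$ to have mass one, and $\int a$ denotes the Liouville integral of $a$. Let $\pi:SM\to M$ be the projection, and $\pi_m^*f(x,v)=f_x(v,\dots,v)$. The norm $\|\cdot\|_\Lip$ includes the supremum norm.

Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ and $\|f\|_{H^s}=\|\Lambda^sf\|_{L^2}$. Let $P_t$ be the spectral projection of $\Lambda$ onto $[1,e^t]$. We say that $f$ \emph{has frequency} $\lambda=e^t$ if $f=(P_{t+1}-P_t)f$. By Sobolev embedding,
\begin{equation}\label{sob}
\|f\|_{C^1}\le C\|f\|_{H^{n+1/2}},\qquad \|P_tf\|_{C^1}\le Ce^{(n+1)t}\|P_tf\|_{H^{-1/2}}.
\end{equation}

\subsection{The geodesic flow}
Let $\phi_t$ be the geodesic flow and $X$ its generator. For a function $a$ on $SM$, we write $a_t=a\circ\phi_t$, and $Ia$ for the collection of its means over the closed orbits. Thus $I_m=I\pi_m^*$. Fix an even $\chi\in C_0^\infty(-\frac12,\frac12)$ with $\chi\ge0$ and integral one, and set $A_0a=\int\chi(t)a_t\,\d t$. Then $IA_0=I$.

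By Liverani's theorem \cite{Liv}, for each $\beta\in(0,1)$ there is $c_0>0$ with
\begin{equation}\label{mix}
\Big|\int a_tb-\int a\int b\Big|\le Ce^{-c_0|t|}\|a\|_{C^\beta}\|b\|_{C^\beta}.
\end{equation}
We can therefore define
\[
\Cov(a,b)=\int_\R\Big(\int a_tb-\int a\int b\Big)\d t .
\]
This symmetric form does not change if we replace $a$ by $A_0a$, or add to $a$ a constant or a function $Xu$ with $u$ and $Xu$ H\"older. By Ratner's theorem \cite{Ratner}, if $a$ is H\"older and $\int a=0$, then $\tau^{-1/2}\int_0^\tau a_t\,\d t$ converges in law, as $\tau\to\infty$, to a centered Gaussian of variance $\Cov(a,a)$.

We also need the positive Liv\v sic theorem of Lopes and Thieullen \cite{LT}, see \cite[Theorem~1.1]{GoL}. For $\alpha\in(0,1)$, there are $\beta>0$ and $C$ such that every $a\in C^\alpha(SM)$ with $Ia\ge0$ can be written as
\begin{equation}\label{LT}
a=Xu+q,\qquad u\in C^\beta,\quad q\ge0,\quad\|q\|_{C^\beta}\le C\|a\|_{C^\alpha}.
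\end{equation}
Applying this to $\|Ia\|_{\ell^\infty}\pm a$, we get for every H\"older $a$, uniformly on $SM$,
\begin{equation}\label{birk}
\Big|\int_0^Ta_t\,\d t\Big|\le T\|Ia\|_{\ell^\infty}+O(1),\qquad\Big|\int a\Big|\le\|Ia\|_{\ell^\infty}.
\end{equation}

\subsection{The normal operator and the linearization}
Guillarmou's normal operator $\Pi_m$, given by
\[
\langle\Pi_mf,h\rangle=\Cov(\pi_m^*f,\pi_m^*h)+\int\pi_m^*f\int\pi_m^*h,
\]
is a \PDO\ of order $-1$ \cite{G}. If $I_m$ is s-injective, then
\begin{equation}\label{Pi}
\|f^\sol\|_{H^{-1/2}}^2\le C\langle\Pi_mf,f\rangle,\qquad f^\sol=Q\Pi_mf,
\end{equation}
with a \PDO\ $Q$ of order $1$, which we may take to be real. See \cite[Lemma~2.1]{GKL} with the remark after it, and \cite[Theorem~4.7]{GoL}.

By \cite[Proposition~2.1]{GL}, for $f$ small in $C^3$,
\begin{equation}\label{taylor}
\big\|L_{g+f}/L_g-1-\tfrac12I_2f\big\|_{\ell^\infty}\le C\|f\|_{C^3}^2 .
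\end{equation}
Finally, if $\tilde g$ is close enough to $g$ in $C^{N+1}$, $N\ge2$, there is a diffeomorphism $\Phi$ homotopic to the identity such that $\Phi^*\tilde g-g$ is solenoidal and as small as we like in $C^N$, see \cite[Lemma~4.1]{GL}.

\subsection{Mapping properties of localized ray transforms}\label{sec_map}
Consider a small geodesic ball in $M$, or the universal cover of $M$. Neither has conjugate points. Let $\Gamma$ be its manifold of geodesics, and let $\Gamma_x\subset\Gamma$ consist of those through $x$. For a smooth compactly supported weight $\kappa$ on the sphere bundle, set $I_{m,\kappa}f(\gamma)=\int_\gamma\kappa\,\pi_m^*f\,\d t$. This is a Fourier Integral Operator (FIO) associated with the conormal bundle of $\{(\gamma,x):x\in\gamma\}$. It maps $H^s$ to $H^{s+1/2}$ for all $s$, and
\[
\WF(I_{m,\kappa}f)\subset\Sigma:=\bigcup_{x\in\pi(\operatorname{supp}\kappa)}N^*\Gamma_x ,
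\]
see \cite{MSU,AS} and \cite[\S25.3]{Hor}. If $\mathcal P$ is a second order differential operator whose principal symbol vanishes on $\Sigma$, the order of $\mathcal PI_{m,\kappa}$ drops by one \cite[Theorem~25.2.4]{Hor}, so it maps $H^s$ to $H^{s-1/2}$. These bounds are uniform for $\kappa$ in bounded subsets of $C_0^\infty$. On each local transversal to the flow, $A_0\pi_m^*$ is a transform of this type, hence
\begin{equation}\label{half}
\|A_0\pi_m^*f\|_{L^2(SM)}\le C\|f\|_{H^{-1/2}}.
\end{equation}

\section{The microlocal range}

\subsection{Surfaces}
Let $M$ be an oriented surface, and let $V$ generate the rotations in the fibers of $SM$. The fiberwise Hilbert transform $H$ multiplies the $k$-th Fourier mode $\mu^{(k)}$ of $\mu\in\mathcal D'(SM)$ by $-i\operatorname{sgn}k$. It is bounded on every $H^s(SM)$. We identify $\mu^{(0)}$ with $\pi_*\mu\in\mathcal D'(M)$. We call $\mu$ \emph{even} if it is preserved by $v\mapsto-v$, and \emph{invariant} if $X\mu=0$.

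Set $X^\perp=[V,X]$. For even invariant $\mu$, the commutator formula of \cite{PU} reduces to
\begin{equation}\label{PU}
XH\mu=X^\perp\pi_*\mu .
\end{equation}
Indeed, $X=X_++X_-$ and $X^\perp=i(X_+-X_-)$, where $X_\pm$ shift the modes by $\pm1$ \cite{GK}. Invariance means $X_+\mu^{(k)}+X_-\mu^{(k+2)}=0$. So only the modes $\pm1$ of $XH\mu$ survive, and they equal $\pm iX_\pm\mu^{(0)}$.

The operator $H$ is not a \PDO\ on $SM$, because its symbol jumps on the characteristic set of $V$. The next proposition is a dual form of the observation in \cite{AS}. The covectors at which this jump matters come from the microlocal range of the ray transform, and there $\mu$ is determined by $\pi_*\mu$.

\begin{Proposition}\label{pr_H}
There are $B\in\Psi^0(SM)$ and an operator $E$, bounded from $H^{s+1/2}(M)$ to $H^s(SM)$ for all $s$, such that every even invariant distribution $\mu$ satisfies
\[
H\mu=B\mu+E\pi_*\mu .
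\]
\end{Proposition}

\begin{proof}
By a microlocal partition of unity, it suffices to write $HP\mu$ in this form when $P\in\Psi^0$ is microsupported in a small conic neighborhood of a given covector $\zeta\ne0$ at $(x,v)\in SM$, with kernel supported near that point.

If $\pm\zeta(V)>0$, trivialize $SM$ locally as $\R^2\times S^1$. For every distribution $u$, the Fourier transform of $Pu$ decays rapidly in the half space $\pm k\le0$. Hence $(H\pm i)P$ is smoothing, and $HP\in\Psi^0$.

If $\zeta(X)\neq0$, then $P=P'X+R$ with $R$ smoothing. Then $HP\mu=HR\mu$, and $HR$ is smoothing.

In the remaining case, $\zeta=\pi^*\xi$ with $\xi\in T_x^*M\setminus0$ and $\xi(v)=0$. Let $D$ be a small open geodesic disk centered at $x$. Let $\Gamma$ be the two-dimensional manifold of its unoriented maximal geodesics, and $p:SD\to\Gamma$ the natural submersion. Since $\mu$ is even and invariant, $\mu=p^*u$ on $SD$ with $u\in\mathcal D'(\Gamma)$. Then $\pi_*\mu=I_D^*u$ in $D$, where $I_D^*=\pi_*p^*$ is the adjoint of the ray transform of $D$, with a suitable density on $\Gamma$. That transform is an elliptic FIO of order $-1/2$. Its canonical relation is the graph of the local diffeomorphism $\mathcal C:T^*D\setminus0\to T^*\Gamma\setminus0$ defined by $p^*\mathcal C(x,\xi)=\pi^*\xi$ at the unit vectors annihilated by $\xi$, see \cite{MSU}.

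Hence there is an FIO $E_0$ of order $1/2$, with compactly supported kernel, such that $E_0I_D^*$ is a \PDO\ equal to the identity microlocally near $\mathcal C(x,\xi)$. We have
\[
P\mu=Pp^*E_0\pi_*\mu+Pp^*(1-E_0I_D^*)u .
\]
Since $p^*\mathcal C(x,\xi)=\zeta$, the operator applied to $u$ is smoothing if the microsupport of $P$ is small. It involves $u$ only near a compact subset of $\Gamma$. There $u=p_*(\beta\mu)$, where $\beta\in C_0^\infty(SD)$ is a fixed function with integral one over the corresponding fibers of $p$. So the last term is a smoothing operator applied to $\mu$. It remains to apply $H$.
\end{proof}

\subsection{Hyperbolic manifolds}\label{sec_hyp}
Let $M$ have curvature $-1$, and set $d=n-1\ge2$. We lift tensor fields to the upper half space $\HH^n$. We parameterize geodesics by their forward and backward endpoints $(y,z)\in Y\times Z$, where $Y,Z\subset\R^d$ are disjoint closed cubes. Let $R_e$ be the reflection of $\R^d$ in the hyperplane $e^\perp$.

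The geodesic $(y,z)$ passes through $x=(x',x_n)$ if and only if
\[
z-x'=-x_n^2(y-x')/|y-x'|^2 .
\]
On $\Gamma_x$ we thus have $\d z=-\vartheta R_{y-z}\,\d y$, where $\vartheta=x_n^2/|y-x'|^2$. With $(\xi,\zeta)$ dual to $(y,z)$, it follows that
\begin{equation}\label{Sigma}
\xi=\vartheta R_{y-z}\zeta,\quad 1/C\le\vartheta\le C,\qquad\text{on }\Sigma .
\end{equation}
The proof below combines a local Fourier expansion with a sublevel set estimate, a scheme used for trilinear smoothing inequalities by Christ \cite{Christ}.

\begin{Proposition}\label{pr_prod}
Let $\kappa\in C_0^\infty(S\HH^n)$ be supported over the interior of $Y\times Z$. Let $f$ have frequency $\lambda$ and $\|f\|_{H^{-1/2}}=1$. Set $u=I_{m,\kappa}f$ and $\delta_0=1/128$. Then for all bounded real $w_1,w_2$,
\[
\Big|\iint u(y,z)w_1(y)w_2(z)\,\d y\,\d z\Big|\le C\lambda^{-\delta_0}\|w_1\|_{L^\infty}\|w_2\|_{L^\infty},
\]
uniformly for $\kappa$ in bounded sets.
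\end{Proposition}

\begin{proof}
We may assume that $\lambda$ is large, and that $w_1$, $w_2$ are bounded by $1$ and supported in $Y$, $Z$. Let $\mathcal P$ be the second order system with symbol $\mathfrak p=\xi\wedge R_{y-z}\zeta$, an analog of John's equations \cite{John}. By \eqref{Sigma}, $\mathfrak p$ vanishes on $\Sigma$, and each of $|\xi|$, $|\zeta|$ is comparable to $|(\xi,\zeta)|$ in a conic neighborhood of $\Sigma$. Outside that neighborhood, $I_{m,\kappa}$ is smoothing. Section~\ref{sec_map} therefore gives, with $L^2$ norms unless indicated otherwise,
\begin{equation}\label{ubounds}
\|u\|_{H^s}\le C_s\lambda^s,\qquad\|\mathcal Pu\|\le C\lambda,\qquad\|\langle D_y\rangle^{-1}u\|+\|\langle D_z\rangle^{-1}u\|\le C/\lambda .
\end{equation}
The last bound expresses the ellipticity of $n-1$ derivatives on the range, as in \cite{AS}.

Fix a real $\varphi\in C_0^\infty(\R^d)$ with $\|\varphi\|=1$. Let $Tw(y,\cdot)$ be the unitary Fourier transform of $\lambda^{d/4}\varphi(\lambda^{1/2}(\cdot-y))w$. Then $T:L^2(\R^d)\to L^2(\R^{2d})$ is an isometry. With $U=(T\otimes T)u$, our integral equals $\langle U,Tw_1\otimes Tw_2\rangle$. Freezing the coefficients of $\mathcal P$ on each window and commuting with the window, we get
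\[
\|\mathfrak pU\|\le\|\mathcal Pu\|+C\big(\lambda^{-1/2}\|u\|_{H^2}+\lambda^{1/2}\|u\|_{H^1}+\lambda\|u\|\big)\le C\lambda^{3/2}.
\]
By \eqref{ubounds}, $u=u_0+\sum\partial_{y_i}u_i$ with all $\|u_i\|\le C/\lambda$. An integration by parts shows that the norm of $U$ over $\{|\xi|\le\lambda^{7/8}\}$ is $O(\lambda^{-1/8})$. The same holds over $\{|\zeta|\le\lambda^{7/8}\}$. Write $\hat\xi=\xi/|\xi|$, and let
\[
\mathcal E=\{|R_{y-z}\hat\xi\wedge\hat\zeta|\le\nu\},\qquad\nu=\lambda^{-1/8}.
\]
Outside these three sets, $|\mathfrak p|\ge\lambda^{13/8}$. So the norm of $U$ over the complement of $\mathcal E$ is $O(\lambda^{-1/8})$. It is now enough to prove
\begin{equation}\label{sub}
(\alpha_1\otimes\alpha_2)(\mathcal E)\le C\nu^{1/8},\qquad\alpha_1=|Tw_1|^2\d y\,\d\xi,\quad\alpha_2=|Tw_2|^2\d z\,\d\zeta,
\end{equation}
because $\mathcal E$ then contributes $O(\nu^{1/16})=O(\lambda^{-\delta_0})$.

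The marginals of $\alpha_1$ in $y$ and of $\alpha_2$ in $z$ have densities at most $1$ and are supported in a fixed ball $\mathcal B$. By the Cauchy--Schwarz inequality with respect to $\alpha_2$,
\[
(\alpha_1\otimes\alpha_2)(\mathcal E)^2\le C\iint\big|\{z\in\mathcal B:|R_{y-z}\hat\xi\wedge R_{y'-z}\hat\xi'|\le2\nu\}\big|\,\d\alpha_1(y,\xi)\,\d\alpha_1(y',\xi').
\]
The function $q(z)=|y-z|^2|y'-z|^2R_{y-z}\hat\xi\wedge R_{y'-z}\hat\xi'$ is a polynomial of degree at most $4$. Since $d\ge2$, there is a unit vector $e$ with $R_e\hat\xi\perp R_{y'-y}\hat\xi'$. At $z=y+|y-y'|e/100$, we get $|q(z)|\ge|y-y'|^4/C$. The Remez inequality \cite{BG} says that on a ball, the set $\{|q|\le t\sup|q|\}$ has measure at most $Ct^{1/4}$. Applied on the double of $\mathcal B$, it bounds the integrand above by $C\nu^{1/4}/|y-y'|$. This is integrable because $d\geq2$, and \eqref{sub} follows.
\end{proof}

\section{Invariant measures}

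\subsection{An obstruction on surfaces}
We write $\|\mu\|$ for the total variation of a measure, and $\|a\|_{1,\infty}=\sup_{t>0}t\,|\{|a|>t\}|$ for the weak $L^1$ quasi-norm.

\begin{Proposition}\label{pr_obs}
Let $M$ be an oriented closed surface, $h\in C^\infty(M)$ and $N\ge0$. There are $C,b>0$ such that for all even invariant finite signed measures $\mu$ and all $\tau\ge1$,
\[
\Big\|\int_0^\tau(X^\perp h)_t\,\d t\Big\|_{1,\infty}\le C\big(1+\|\mu\|+e^{b\tau}\|\pi_*\mu-h\|_{H^{-N}}\big).
\]
\end{Proposition}

\begin{proof}
Let $U_ta=a_t$. With $B$, $E$ as in Proposition~\ref{pr_H}, set
\[
B_\tau=U_\tau BU_{-\tau},\qquad\mathcal G_\tau=\int_0^\tau U_tX^\perp\,\d t-(U_\tau-1)E .
\]
Integrating \eqref{PU} along the flow and using $U_\tau\mu=\mu$, we get $(B_\tau-B)\mu=\mathcal G_\tau\pi_*\mu$. Let $J$ be the heat operator of the Sasaki metric at time $r^2$, $0<r\le1$. Then
\begin{equation}\label{four}
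\mathcal G_\tau h=(B_\tau-B)J\mu+[J,B_\tau-B]\mu+J\mathcal G_\tau(h-\pi_*\mu)+(1-J)\mathcal G_\tau h .
\end{equation}
The operator $B$ is of weak type $(1,1)$ \cite[Chapter~VI]{Stein}. So is $B_\tau$, \emph{with the same constant}, since the flow preserves the measure. As $\|J\mu\|_{L^1}\le\|\mu\|$, the first term has quasi-norm at most $C\|\mu\|$, with $C$ independent of $\tau$ and $r$.

Each seminorm of $B_\tau$ in $\Psi^0_{1,0}$ grows at most exponentially in $\tau$. Indeed, the topology of that space is given by the $L^2$ operator norms of the iterated commutators with smooth vector fields \cite{CM}. The operator $U_\tau$ is unitary, and the push-forward of a vector field by $\phi_\tau$ is $O(e^{C_k\tau})$ in $C^k$. Next, $r^{-1/2}(1-J)$ is bounded in $\Psi^{1/2}_{1,0}$. Thus each seminorm of $r^{-1/2}[J,B_\tau-B]$ in $\Psi^{-1/2}_{1,0}$ grows at most exponentially, uniformly in $r$. Operators in that class have kernels $O(\operatorname{dist}^{-5/2})$, which are integrable on the three-dimensional $SM$. So the second term in \eqref{four} has $L^1$ norm at most $Cr^{1/2}e^{C_1\tau}\|\mu\|$, with some $C_1>0$.

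On each Sobolev space, the norm of $U_t$ grows at most exponentially. After increasing $C_1$, the last two terms are bounded in $L^2$ by $Cr^{-N-1}e^{C_1\tau}\|h-\pi_*\mu\|_{H^{-N}}$ and $Cre^{C_1\tau}$. Take $r=e^{-2C_1\tau}$. Since $\|(U_\tau-1)Eh\|_{L^2}\le C$, the proposition follows.
\end{proof}

\subsection{Riesz products on hyperbolic manifolds}
In the rest of this section, $M$ has curvature $-1$ and $n\ge3$. The strong stable and unstable leaves are copies of $\R^d$, which $\phi_t$ dilates by $e^{-t}$ and $e^t$, respectively. Let $\nabla_s$, $\nabla_u$ be the gradients along them. Let $L$ be a large parameter, and set $p(\tau)=(\chi*\chi)(\tau-L)$. We first turn \eqref{mix} into an estimate with a relative error, by the thickening argument of Margulis.

\begin{Lemma}\label{lem_cut}
There is $c>0$ such that for large $L$ and all positive Lipschitz $F$, $G$ with $|\nabla_u\log F|\le e^{cL}$ and $|\nabla_s\log G|\le e^{cL}$,
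\[
\int_\R p(\tau)\Big(\int FG_\tau\Big)\d\tau=\big(1+O(e^{-cL})\big)\int F\int G .
\]
\end{Lemma}

\begin{proof}
Let $A_s^r$, $A_u^r$ be the convolutions along the stable and the unstable leaves with a fixed smooth radial probability density, rescaled to be supported in a ball of radius $r$. They come from measure preserving actions of $\R^d$ on the frame bundle, so they are self-adjoint and preserve integrals, as does $A_0$. Take $r=e^{-2cL}$ and
\[
F'=A_s^rA_0A_u^rF,\qquad G''=A_0A_s^rG,\qquad G'=A_u^rG''.
\]
The three foliations are smooth and transversal, so both triple products have kernels of size $O(r^{-2n})$ in $C^1$. Normalizing $\int F=\int G=1$, we get $\|F'\|_{C^1}+\|G'\|_{C^1}\le Cr^{-2n}$.

The left-hand side in the lemma is $\int(A_0F)(A_0G)_L$. By the hypotheses, $A_0F$ equals $A_0A_u^rF$ and $(A_0G)_L$ equals $A_s^r(G''_L)$, up to factors $1+O(e^{-cL})$. So the left-hand side is $(1+O(e^{-cL}))\int F'G''_L$. We have $G'_L=A_u^{re^{-L}}(G''_L)$. Moving this average onto $F'$ and using \eqref{mix}, we get
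\[
\int F'G''_L=\int F'G'_L+O(e^{-L}r^{-2n})=1+O(e^{-c_0L}r^{-4n}+e^{-L}r^{-2n}).
\]
This proves the lemma for $c$ small.
\end{proof}

\begin{Proposition}\label{pr_R}
Fix $m$. There are $\eta,\delta\in(0,1/2)$ and $L_0,C>0$ with the following property. Let $L\ge L_0$, and let $\psi$ be a function on $SM$ with
\begin{equation}\label{psi}
\int\psi=0,\qquad\psi\ge-1/2,\qquad\|\psi\|_{L^2}\le L^{-2},\qquad\|\psi\|_\Lip\le e^{\eta L}.
\end{equation}
Then there is a finite measure $\mu$ on $SM$ such that

(a) $|\mu(a)|\le(L+1)\|Ia\|_{\ell^\infty}$ for all Lipschitz $a$;

(b) $|\mu(a)-L\int a-\Cov(a,\psi)|\le CL^{-3}$ if $\|a\|_{L^2}\le1$ and $\|a\|_\Lip\le e^{(n+1)L}$;

(c) $|\mu(A_0\pi_m^*f)|\le C\lambda^{-\delta}\|f\|_{H^{-1/2}}$ if $f$ has frequency $\lambda\ge e^L$.
\end{Proposition}

\begin{proof}
We take $\eta<c/2$, with $c$ as in Lemma~\ref{lem_cut}, and restrict it further at the end. The number $L_0$ is large depending on $\eta$. Let $\tau_0=0$, and let the gaps $\tau_{i+1}-\tau_i$, $i\in\mathbf Z$, be independent random variables with density $p$. They lie in $[L-1,L+1]$ and have mean $L$. Let $\E$ denote integration both over the gaps and over $SM$. For $j\ge0$, $k\ge1$, set
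\[
\rho_{j,k}=\prod_{i=-j}^k(1+\psi_{\tau_i}),\qquad\bar a=\int_0^{\tau_1}a_t\,\d t,\qquad\mu_{j,k}(a)=\frac{\E(\bar a\rho_{j,k})}{\E\rho_{j,k}} .
\]
The $\mu_{j,k}$ are positive measures of mass at most $L+1$. Let $\mu$ be a weak limit point of $l^{-1}\sum_{j=0}^{l-1}\mu_{j,l-j}$ as $l\to\infty$. By the stationarity of the gaps and the invariance of the Liouville measure,
\[
\sum_{j=0}^{l-1}\mu_{j,l-j}(a)=\frac1{\E\rho_{0,l}}\E\Big(\rho_{0,l}\int_0^{\tau_l}a_t\,\d t\Big).
\]
So \eqref{birk} gives (a). It suffices to prove (b) and (c) for $\mu_{j,k}$ with $j$, $k$ large enough, depending on $L$ and $\lambda$.

We will use the following consequence of \eqref{psi} and of the contraction along the leaves. Any product of factors $1+\psi_t$, taken over times $t\le0$ at least $L-1$ apart, satisfies
\begin{equation}\label{dist}
|\nabla_u\log(\text{product})|\le4e^{\eta L}.
\end{equation}
The same holds with $\nabla_s$ for times $t\ge0$. Both bounds pass to averages of such products.

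\smallskip
\emph{Proof of (b).} Fix an integer $K\ge2n+3$ with $c_0K\ge2n+6$, where $c_0$ corresponds to $\beta=1/2$ in \eqref{mix}. Let $j,k>K$. Expand
\[
\rho_{K,K}=1+\sum_{|i|\le K}\psi_{\tau_i}+\rho'.
\]
Since $|\nabla\log(\psi^2+L^{-4})|\le L^2e^{\eta L}$, we can apply Lemma~\ref{lem_cut} to products of translates of $\psi^2+L^{-4}$, one gap at a time. It shows that a product of $l$ distinct factors $\psi_{\tau_i}^2$ has expectation at most $(4L^{-4})^l$. Hence $\E|\rho'|^2\le CL^{-8}$. We also have $\E|\bar a|^2\le(L+1)^2\|a\|_{L^2}^2$. Therefore, for every $a\in L^2$,
\begin{equation}\label{expand}
\mu_{K,K}(a)=L\int a+\sum_{|i|\le K}\E(\bar a\psi_{\tau_i})+O(L^{-3})\|a\|_{L^2},
\end{equation}
and in particular $|\mu_{K,K}(a)|\le CL\|a\|_{L^2}$. By stationarity, the sum equals $\E\big(\psi\int_{\tau_{-K}}^{\tau_{K+1}}a_t\,\d t\big)$. For $a$ as in (b), this is $\Cov(a,\psi)+O(e^{-L})$, by \eqref{mix} and the choice of $K$.

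To compare $\mu_{j,k}$ with $\mu_{K,K}$, let $a'$ be one of the functions $1+\max(\pm a,0)$, whose difference is $a$. Then $|\nabla\log a'|\le e^{(n+1)L}\le e^{(K-1)(L-1)}$. Fix all the gaps except $\tau_{-K}-\tau_{-K-1}$, and apply Lemma~\ref{lem_cut} to
\[
F=\prod_{-j\le i<-K}(1+\psi_{\tau_i-\tau_{-K-1}}),\qquad G=(\overline{a'}\rho_{K,k})_{-\tau_{-K}} .
\]
Its hypotheses hold by \eqref{dist}, because the factor $\overline{a'}$ adds at most $1$ to $|\nabla_s\log G|$. Do the same at the gap $\tau_{K+1}-\tau_K$, and average over the remaining gaps. Up to a factor $1+O(e^{-cL})$, we find that $\E(\overline{a'}\rho_{j,k})$ is $\E(\overline{a'}\rho_{K,K})$ times the expectations of the two removed products. The same factorization holds without $\overline{a'}$. Thus $\mu_{j,k}(a')=(1+O(e^{-cL}))\mu_{K,K}(a')$, and $\mu_{j,k}(a)=\mu_{K,K}(a)+O(Le^{-cL})$. With \eqref{expand}, this proves (b).

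\smallskip
\emph{Proof of (c).} Let $\|f\|_{H^{-1/2}}=1$ and $r=\lambda^{-n-2}$. Now let $F$ and $G$ be the averages over the gaps of
\[
\prod_{-j\le i\le0}(1+\psi_{\tau_i})\quad\text{and}\quad\prod_{1\le i\le k}(1+\psi_{\tau_i-\tau_1}),
\]
rescaled so that $\int F=\int G=1$. By Lemma~\ref{lem_cut}, the rescaled denominator of $\mu_{j,k}$ is at least $1/2$. Translating along the flow in the numerator, we get
\begin{equation}\label{W}
|\mu_{j,k}(A_0\pi_m^*f)|\le2\Big|\iint W(t,t')\Big(\int\pi_m^*f\,F_{-t}G_{t'}\Big)\d t\,\d t'\Big|,
\end{equation}
where $W(t,t')=p(t+t')\int_{-t'}^t\chi(s)\,\d s$. This function is supported in $[-1,L+2]^2$, and its derivatives are bounded independently of $L$.

\emph{Step 1: averages of $F$ and $G$.} We claim that the mean of $F^\sharp=\sup_{|t|\le2L}F_t$ over any stable ball of radius at least $r$ is at most $\lambda^{C_2\eta}$, with $C_2\ge1$ depending only on $n$. The same holds for $G$ and unstable balls, by symmetry.

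Let $l=\lceil2L^{-1}\log(1/r)\rceil$. Then $l\ge8$ and $lL\le(2n+5)\log\lambda$. For $j\ge l$, let $\tilde F$ be the average over the gaps of $\prod_{-j\le i\le-l}(1+\psi_{\tau_i-\tau_{-l}})$, rescaled to have integral one. Each of the $l$ omitted factors lies in $[1/2,2e^{\eta L}]$, and the density of $\tau_{-l}$ is at most $\sup p$. Hence
\[
F^\sharp\le C(4e^{\eta L})^l\int_{lL/2}^{2lL}\tilde F_{-t}\,\d t .
\]
By \eqref{dist}, $\tilde F$ varies by a bounded factor on unstable balls of radius $e^{-\eta L}$. Thickening by such balls shows that its integral over a unit ball in a weak stable leaf is at most $Ce^{d\eta L}$. For $t\ge lL/2$, the map $\phi_{-t}$ dilates our stable ball to one of radius at least $1$. Covering by unit balls, we see that each unit interval of $t$ contributes at most $Ce^{d\eta L}$ to the mean of the integral above. So the mean of $F^\sharp$ is at most $ClL(4e^{\eta L})^le^{d\eta L}$, which proves the claim for $L_0$ large.

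\emph{Step 2: reduction to the endpoints.} By a fixed partition of unity, we localize the integral over $SM$ in \eqref{W} to a small set, and lift it to the coordinates of Section~\ref{sec_hyp}. Let $b_\pm$ be the Busemann time coordinates on the geodesics in $Y\times Z$. That is, $Xb_\pm=1$, $b_-$ is constant on the unstable leaves, and $b_+$ on the stable ones. We may assume $|b_\pm|\le1$ on our small set. The difference $b_+-b_-$ is a smooth function of $(y,z)$.

Let $F^\alpha(y,z)$ be the value of $F$ at the point of the geodesic $(y,z)$ where $b_-=\alpha$, and let $G^\beta(y,z)$ be the value of $G$ where $b_+=\beta$. Substitute $\alpha=b_--t$, $\beta=b_++t'$. The localized integral becomes
\[
\int_{-L-3}^2\int_{-2}^{L+3}\Big(\iint u\,F^\alpha G^\beta\,\d y\,\d z\Big)\d\beta\,\d\alpha,\qquad u=I_{m,\kappa}f .
\]
Here $\kappa$ is the product of $W(b_--\alpha,\beta-b_+)$, the cutoff and the Liouville density. It stays in a bounded subset of $C_0^\infty$ as $\alpha$, $\beta$ and $L$ vary.

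Set $\Theta=C\lambda^{C_2\eta}$. Varying $y$ with $z$ and $b_-=\alpha\le2$ fixed is a motion along an unstable leaf with bounded speed. So \eqref{dist} gives $|\nabla_y\log F^\alpha|\le\Theta$, and likewise $|\nabla_z\log G^\beta|\le\Theta$. Also, $F^\alpha(y,z)$ is at most the value of $F^\sharp$ at the point where $b_+=0$, and that point moves in a stable leaf as $z$ varies. By Step~1, the means of $F^\alpha(y,\cdot)$ over cubes of side comparable to $r$ are at most $\Theta$. The same holds for $G^\beta(\cdot,z)$.

\emph{Step 3: separation of variables.} Let $\delta=\delta_0/(4d+2)$, and require $4C_2\eta\le\delta$. Divide $Y$ and $Z$ into cubes of side comparable to $\lambda^{-2\delta}$, and subdivide those into small cubes of side comparable to $r$. On a product of two large cubes, with center $(y_0,z_0)$,
\[
F^\alpha(y,z)G^\beta(y,z)=\big(1+O(\Theta\lambda^{-2\delta})\big)G^\beta(y,z_0)F^\alpha(y_0,z).
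\]
By \eqref{sob}, $u$ varies by $O(1/\lambda)$ on products of small cubes. In the integrals against $u$ and against $|u|$, we can therefore replace $G^\beta(\cdot,z_0)$ and $F^\alpha(y_0,\cdot)$ by their means over the small cubes, with total error $O(\Theta^2/\lambda)$. The new functions are bounded by $\Theta$. We apply Proposition~\ref{pr_prod} to the main term on each of the $O(\lambda^{4d\delta})$ products of large cubes, and use $\|u\|_{L^1}\le C$ for the error term. This gives
\[
\Big|\iint uF^\alpha G^\beta\,\d y\,\d z\Big|\le C\Theta^2\big(\lambda^{4d\delta-\delta_0}+\Theta\lambda^{-2\delta}+\lambda^{-1}\big)\le C\lambda^{-5\delta/4}.
\]
The integration in $\alpha$, $\beta$ costs a factor $CL^2\le C\log^2\lambda$, and (c) follows.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm2}]
(a) Let $a=\pi_m^*f$ and $\eps=\|Ia\|_{\ell^\infty}$. By \eqref{LT}, $\eps\pm a=Xu^\pm+q^\pm$ with $q^\pm\ge0$ and $\|q^\pm\|_{C^\beta}\le C$. Then
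\[
\Cov(a,a)=-\Cov(q^+,q^-)=\int_\R\Big(\int q^+\int q^--\int q^+_tq^-\Big)\d t .
\]
Since $q^\pm\ge0$, the integrand is at most $\int q^+\int q^-=\eps^2-(\int a)^2\le\eps^2$. By \eqref{mix}, it is also at most $Ce^{-c_0|t|}$. Integrating the smaller of the two bounds gives $\Cov(a,a)\le C\omega(\eps)^2$. Now (a) follows from \eqref{birk} and \eqref{Pi}.

\smallskip
(b) Fix a non-constant $h\in C^\infty(M)$ and any $N'\ge0$. We first show that for every small $\eps$, there is $f\in C^\infty(M)$ with
\begin{equation}\label{bad}
\|I_0f\|_{\ell^\infty}\le\eps,\qquad\|f\|_{H^{N'}}\le\eps^{2/3},\qquad\langle f,h\rangle\ge c\,\omega(\eps).
\end{equation}
If $M$ is not orientable, Proposition~\ref{pr_obs} and the central limit theorem are applied below to the lifts of $h$ and $\mu$ to the orientable double cover.

Up to sign, $X^\perp h=\pi_1^*(\star\d h)$, and the form $\star\d h$ is solenoidal and nonzero. Since $I_1$ is s-injective, \eqref{Pi} gives $\Cov(X^\perp h,X^\perp h)>0$. By the central limit theorem, the left-hand side in Proposition~\ref{pr_obs} is at least $\sqrt\tau/C$ for large $\tau$. That proposition then shows that, for a small fixed $c_1>0$ and all large $\tau$, the function $h$ does not belong to
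\[
\mathcal K=\big\{\pi_*\mu+w:\ \mu\text{ even, invariant},\ \|\mu\|\le c_1\sqrt\tau,\ \|w\|_{H^{-N'}}\le c_1\sqrt\tau e^{-b\tau}\big\}.
\]
This set is convex and weakly compact in $\mathcal D'(M)$. By the Hahn--Banach theorem, some $f\in C^\infty(M)$ strictly separates $h$ from it. Taking for $\mu$ multiples of the symmetrized measures on closed orbits, we get
\[
\langle f,h\rangle>c_1\sqrt\tau\big(\|I_0f\|_{\ell^\infty}+e^{-b\tau}\|f\|_{H^{N'}}\big).
\]
Choose $\tau$ so that $\eps=e^{-3b\tau}$, and scale $f$ to make the sum in parentheses equal to $\eps$. This proves \eqref{bad}, and with $N'$ large, the case $m=0$.

The divergence on trace free symmetric $2$-tensors is elliptic on a surface. It is onto, because an Anosov surface has negative Euler characteristic and hence no nonzero conformal Killing fields. Adding a trace free tensor to $hg/2$, we can thus find a smooth solenoidal $2$-tensor $\mathsf h$ with trace $h$. Since $I_2(fg)=I_0f$ and $\langle(fg)^\sol,\mathsf h\rangle=\langle f,h\rangle$, the case $m=2$ follows.

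\smallskip
(c) By density, we may assume that $f$ is smooth and solenoidal. Set $\eps=\|I_mf\|_{\ell^\infty}$ and $\sigma(t)=\|P_tf\|_{H^{-1/2}}$. With the constants of Proposition~\ref{pr_R}, let $L\ge L_0$ and
\[
t=\frac{\eta L}{n+1},\qquad a=A_0\pi_m^*P_Lf,\qquad\mathcal T=\sum_{l\ge0}e^{-\delta(L+l)}\sigma(L+l+1).
\]
The mean $\int\pi_m^*f$ is the pairing of $f$ with a parallel tensor, so $P_L$ does not change it. Hence $|\int a|\le\eps$.

Let $\psi$ satisfy \eqref{psi}, and let $\mu$ be the corresponding measure. Split $(1-P_L)f$ into pieces of frequencies $e^{L+l}$. Parts (a) and (c) of Proposition~\ref{pr_R} give $|\mu(a)|\le(L+1)\eps+C\mathcal T$. By \eqref{sob} and \eqref{half}, part (b) applies to $a/(C\sigma(L))$. Therefore
\begin{equation}\label{cov}
|\Cov(a,\psi)|\le C\big(L\eps+\mathcal T+L^{-3}\sigma(L)\big).
\end{equation}

We now choose $\psi$. We may assume $\sigma(t)>0$. Let $h=Q^*\Lambda^{-1}P_tf/\sigma(t)$. By \eqref{Pi},
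\[
\langle\Pi_mf,h\rangle=\sigma(t),\qquad\|h\|_{H^{k-1/2}}\le C_ke^{kt},\quad k\ge0 .
\]
Since $t\le L/2$ and $\delta\le1/2$,
\[
|\langle\Pi_m(1-P_L)f,h\rangle|\le Ce^t\|(1-P_L)f\|_{H^{-3/2}}\le C\mathcal T .
\]
The function $b=A_0\pi_m^*h$ satisfies $\|b\|_{L^2}\le C$ and $\|b\|_\Lip\le Ce^{\eta L}$, and we obtain
\[
\sigma(t)\le|\Cov(a,b)|+C\eps+C\mathcal T .
\]
Let $b^\pm=\max(\pm b,0)$. For a small fixed $c_1>0$, both functions $\psi=c_1L^{-2}(b^\pm-\int b^\pm)$ satisfy \eqref{psi}. So \eqref{cov} yields
\begin{equation}\label{rec}
\sigma(t)\le C\big(L^3\eps+L^2\mathcal T+L^{-1}\sigma(L)\big).
\end{equation}

For $t_1\ge L_0$, let $\mathcal S=\sup_{t\ge t_1}\sigma(t)/t^3$, which is finite. If $t\ge t_1$, then $L\ge t_1$, so $\sigma(L)\le L^3\mathcal S$ and $\mathcal T\le C\mathcal S$. As $L$ is a fixed multiple of $t$, \eqref{rec} gives $\mathcal S\le C\eps+C\mathcal S/t_1$, with $C$ independent of $t_1$ and $f$. Fixing $t_1$ large, we get $\sigma(t)\le Ct^3\eps$ for $t\ge t_1$. Hence, for $s>1/2$,
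\[
\|f\|_{H^{-s}}\le\sigma(t_1)+\sum_{l\ge0}e^{-(s-1/2)(t_1+l)}\sigma(t_1+l+1)\le C\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
(a), (c) Choose $\Phi$ homotopic to the identity so that $f=\Phi^*\tilde g-g$ is solenoidal and small in $C^N$. This does not change the marked length spectrum. Take $s=1/2$ in case (a). In case (c), we may assume $s\le1$. Set $x=\|f\|_{H^{-s}}$. Since $N\ge4n+15$, interpolation gives $\|f\|_{C^3}\le C\|f\|_{H^{n+3}}\le Cx^{3/4}$. By \eqref{taylor},
\[
\|I_2f\|_{\ell^\infty}\le2\mathcal L(\tilde g)+Cx^{3/2}.
\]
The function $\omega$ is increasing and subadditive. So Theorem~\ref{thm2} gives $x\le C\omega(\mathcal L(\tilde g))+C\omega(x^{3/2})$ in case (a), and $x\le C\mathcal L(\tilde g)+Cx^{3/2}$ in case (c). The last terms can be absorbed because $x$ is small.

\smallskip
(b) Take $f$ as in \eqref{bad} with $N'=N+3$, and let $g_\eps=(1+f)g$. Then $g_\eps\to g$ in $C^{N+1}$. By \eqref{taylor}, $\mathcal L(g_\eps)\le\eps/2+C\eps^{4/3}\le\eps$ for small $\eps$.

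Suppose that the lower bound fails. Then along a sequence $\eps\to0$, there are diffeomorphisms $\Phi$ such that $k=\Phi^*g_\eps-g$ satisfies $\|k\|_{C^N}\le1$ and $\|k\|_{H^{-N}}=o(\omega(\eps))$. In particular, $k\to0$ in $C^2$. The maps $\Phi$ are isometries between metrics converging to $g$ in $C^2$. By the transformation law of the Christoffel symbols they are bounded in $C^2$, so a subsequence converges in $C^1$ to an isometry of $g$. Composing on the right with its inverse does not change the Sobolev norms of $k$. We may thus assume that $\Phi(x)=\exp_xv(x)$ with $v\to0$ in $C^1$. Then
\[
k=fg+\operatorname{Lie}_vg+\mathcal R,\qquad|\mathcal R|\le C\big(|v|+|\nabla v|+\|f\|_{C^1}\big)\big(|v|+|\nabla v|\big).
\]
There are no nonzero Killing fields, so Korn's inequality reads $\|v\|_{H^1}\le C\|\operatorname{Lie}_vg\|_{L^2}$. Absorbing $\mathcal R$, we get $\|v\|_{H^1}\le C(\|k\|_{L^2}+\|f\|_{L^2})$. Since $\|k\|_{L^2}^2\le\|k\|_{H^{-N}}\|k\|_{H^N}$,
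\[
\|\mathcal R\|_{L^1}\le C\big(\|k\|_{L^2}^2+\|f\|_{C^1}^2\big)\le C\big(\|k\|_{H^{-N}}+\eps^{4/3}\big).
\]
The solenoidal tensor $\mathsf h$ constructed above is orthogonal to $\operatorname{Lie}_vg$. Pairing with it gives
\[
c\,\omega(\eps)\le\langle f,h\rangle=\langle k-\mathcal R,\mathsf h\rangle\le C\big(\|k\|_{H^{-N}}+\eps^{4/3}\big)=o(\omega(\eps)),
\]
a contradiction.
\end{proof}

In the proof of (c), the assumption $n\ge3$ entered only through Proposition~\ref{pr_prod}. For $n=2$, the cone \eqref{Sigma} has non-empty interior and the symbol $\mathfrak p$ vanishes identically. That openness is what made Proposition~\ref{pr_H} possible. For $n\ge3$, the cone $\Sigma$ has codimension $n-2$ for any metric without conjugate points. The next example shows that positive codimension alone does not imply Proposition~\ref{pr_prod}.

\begin{example}\label{ex}
Parameterize lines in the Euclidean $\R^n$ by their points $(y,1)$ and $(z,-1)$. Then $\xi$ and $\zeta$ are parallel on $\Sigma$. Let $f=\lambda\chi(\lambda x_n)\varphi(x')e^{i\lambda x_1}$ with $0\ne\varphi\in C_0^\infty(\R^{n-1})$. Its $H^s$ norm is comparable to $\lambda^{s+1/2}$. Its integral over the line $(y,z)$, with respect to $\d x_n$, is
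\[
e^{i\lambda y_1/2}e^{i\lambda z_1/2}\Big(\varphi\Big(\frac{y+z}2\Big)\int\chi(s)e^{is(y_1-z_1)/2}\,\d s+O(1/\lambda)\Big).
\]
The correlation of this function with products $w_1(y)w_2(z)$ does not decay as $\lambda\to\infty$. In $\HH^n$, this is prevented by the dependence of $R_{y-z}$ on both endpoints. To extend part (c) to variable curvature by our method, one would need a substitute for that property.
\end{example}

\end{document}
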